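\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\hg}{\widehat{g}}
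\newcommand{\ip}[1]{\langle #1\rangle}

\title{Learning general Gaussian mixtures with squared polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Kontonis and Shah proved that a well-conditioned mixture of $k$ Gaussians in $d$ dimensions can be learned to total variation error $\eps$, with no separation between its components, using $d^{\poly(k/\eps)}$ samples and time. Their proof goes through diffusion models, a clustering procedure and a piecewise polynomial approximation of the score function. We give a short, self-contained proof of their theorem that uses none of these. The bound we obtain does not depend on the mixing weights, and the radius of the parameters leaves the exponent.

The key fact is that a Gaussian is close to a squared low-degree polynomial times any crude estimate of itself. PCA turns single samples into such estimates. The resulting densities lie in a convex family, which we fit by stochastic gradient ascent on the log-likelihood. The same argument gives an exponent logarithmic in $1/\eps$ when the weights are bounded below. Combined with a list-decoding theorem of Ivkov and Kothari, it also learns mixtures with arbitrary nonsingular covariances.
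\end{abstract}

\tableofcontents

\section{Introduction}

The problem of fitting a mixture of Gaussians to data dates from Pearson~\cite{Pea94}. Since Dasgupta~\cite{Das99} gave an efficient algorithm for well-separated components, it has been a standard test case for algorithms in high-dimensional statistics.

\paragraph{Density estimation without separation}
When the components may overlap, the natural goal is a distribution within total variation distance $\eps$ of the mixture. For $k$ components in $\R^d$, the number of samples needed is $\widetilde\Theta(kd^2/\eps^2)$~\cite{ABH18}, but the estimator achieving this takes time exponential in $d$. Moment methods run in polynomial time for fixed $k$, at a cost doubly exponential in $k$~\cite{MV10,BDJ22}. Statistical query algorithms need time $d^{\Omega(k)}$~\cite{DKS17}.

Chen, Kontonis and Shah~\cite{CKS24} reached $d^{\poly(k/\eps)}$ for well-conditioned mixtures. They use a convergence theorem for diffusion models to reduce the problem to score estimation. They then enumerate crude parameters, partition $\R^d$ by approximate likelihood ratio tests, and show that distant components can be deleted from the score inside each cell. Finally they approximate what remains by polynomials and bound the generalization error of a clipped regression. We know of no other proof of their theorem, and it is natural to ask:

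\begin{center}
\emph{How much of this machinery does the $d^{\poly(k/\eps)}$ bound require?}
\end{center}

\noindent We show that only a simplified form of the crude estimation step need be kept. The rest can be replaced by one inequality for Hermite expansions and one run of gradient ascent.

\paragraph{Square roots of densities}
We approximate the \emph{square root} of each component's density instead of the score of the mixture. Squaring the approximations gives probability densities. These can be added, so there is no need to decide which component is responsible for which region of space.

\subsection{Our results and techniques}

We work with the class of mixtures introduced in~\cite{CKS24}.

\begin{definition}[Well-conditioned mixture]\label{def:wc}
Let $\cM=\sum_{i=1}^k\lambda_i\cN_i$, where $\cN_i=\cN(\mu_i,Q_i)$ are Gaussians on $\R^d$, and let $0<\alpha\le1\le\beta$. The mixture is \emph{$(\alpha,\beta,R)$-well-conditioned} if
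\[
\alpha\,\Id\preceq Q_i\preceq\beta\,\Id\qquad\text{and}\qquad\|\mu_i\|+\|Q_i-\Id\|_F\le R\qquad\text{for all }i .
\]
We put $\kappa=\beta/\alpha$ and $\lmin=\min_i\lambda_i$. The mixture is \emph{$\tau$-well-conditioned} if moreover $\kappa\log R\le\tau$.
\end{definition}

\noindent Bounds of the form $d^{\poly(\kappa\log R)}$ degenerate when $d$ or $R$ is near $1$, so we take $d,R\ge2$ throughout.

\begin{theorem}[Informal, see Theorem~\ref{thm:main}]\label{thm:informal}
From $N=d^{O(k^2\tau^2/\eps^4)}$ samples of a $\tau$-well-conditioned mixture $\cM$ of $k$ Gaussians, one can build in time $\poly(N)$ a sampler whose output is within total variation distance $\eps$ of $\cM$. Each call to the sampler takes time $\poly(N)$.
\end{theorem}

\noindent This contains the learning guarantee of \cite[Theorems 1.2 and 3.2]{CKS24}, whose sample bound is $d^{\poly(k\tau/(\lmin\eps))}$. Our algorithm is different from theirs, and we make no claim about score estimation. Beyond textbook linear algebra and probability, the proof uses only two classical identities for Hermite polynomials (Fact~\ref{fact:hermite}).

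\paragraph{Two further consequences}
Section~\ref{sec:ext}, which the main proof does not use, varies one ingredient at a time. A sharper tail estimate gives the bound $R^8d^{O((k\kappa/\lmin)^2\log(1/\eps))}$. This answers, for $\lmin\ge1/\poly(k)$, the question in~\cite{CKS24} of whether the dependence on $\eps$ can be improved. Replacing PCA by the algorithm of~\cite{IK22} gives the bound $d^{\poly(k/\eps)}$ for all mixtures with nonsingular covariances. To our knowledge both statements are new.

\subsection{Related work}

\paragraph{Learning mixtures of Gaussians}
The plan of first finding crude parameters and then correcting them with low-degree polynomials comes from~\cite{CKS24}. So does the use of PCA on second moments for the means and on fourth moments for the covariances. Spectral projection for mixtures goes back to~\cite{VW04,AM05}. Faster algorithms are known for spherical components~\cite{DK20,GKL24,DK24}, including a recent polynomial-time algorithm of Do and Dao~\cite{DD26}. The works \cite{DK24,DD26} expand the ratio of a mixture to a reference Gaussian in Hermite polynomials, whereas we expand the square root of such a ratio.

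\paragraph{Squared and positive semidefinite models}
Densities of the form (polynomial)$^2\times$(Gaussian) were used for maximum likelihood estimation by Gallant and Nychka~\cite{GN87}. Cai et al.~\cite{CMM24} use them for variational inference, after standardizing by a rough Gaussian fit. Their convex parametrization by a positive semidefinite matrix is a PSD model in the sense of~\cite{MBR20,RC21}. The truncation in Lemma~\ref{lem:approx} is the same argument as the photon-number cutoff for quantum states of bounded energy; see~\cite{MMB24}.

\paragraph{Maximum likelihood on convex families}
Baraud and Birg\'e~\cite{BB18} showed that maximum likelihood over a convex family of densities is robust to misspecification in Hellinger distance. Proposition~\ref{prop:fit} is an algorithmic form of this phenomenon, proved with Zinkevich's analysis of online gradient descent~\cite{Zin03}. Stochastic first-order methods for the same objective appear in quantum state tomography~\cite{TCL22}. Our contribution is to show that these tools together solve the mixture problem.

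\section{Technical overview}

The proof has three steps. They communicate through a single quantity $\Delta(\cN,\gamma)$, defined in \eqref{eq:Delta}, which measures how far a Gaussian $\cN$ is from a \emph{reference} Gaussian $\gamma$. We need $\Delta$ to be bounded independently of $d$, but we never need it to be small.

\subsection{Approximating a Gaussian by a squared polynomial}

\begin{lemma}[Informal, see Lemma~\ref{lem:approx}]
Every Gaussian $\cN$ is $\eps$-close to a density $p^2\gamma$, where $p$ is a polynomial of degree $O(1+\Delta(\cN,\gamma)^2/\eps^2)$.
\end{lemma}

\paragraph{Why the square root?}
The ratio $\cN/\gamma$ lies in $L^2(\gamma)$ only if $\cN$ has less than twice the variance of $\gamma$ in every direction, which a crude estimate cannot guarantee. In contrast, $\sqrt{\cN/\gamma}$ is always a unit vector of $L^2(\gamma)$. Its average Hermite degree turns out to be exactly $\Delta^2/4$, so Markov's inequality lets us truncate it.

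\subsection{Crude estimates via PCA}

\begin{lemma}[Informal, see Lemma~\ref{lem:crude}]
In polynomial time one can produce a Gaussian $\gamma$ whose expected distance $\Delta$ from a random component of $\cM$ is $O(k\kappa)$.
\end{lemma}

\noindent A sample $x$ from $\cN_i$ is a noisy copy of $\mu_i$, and projecting it onto the top $k$ principal components removes all but $k$ dimensions of the noise. What is left of $x$ is nearly centered, so its outer product with itself is a noisy copy of $Q_i$. We denoise that in the same way. Each sample thus names its own candidate, and no nets are needed.

\subsection{Avoiding the clustering step}

Given references $\gamma_1,\dots,\gamma_L$, all mixtures of the densities $p^2\gamma_j$ lie in one convex family $\cG$, linearly parametrized by positive semidefinite matrices of trace one. Useless references only enlarge $\cG$, so we never have to select among them.

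\begin{proposition}[Informal, see Proposition~\ref{prop:fit}]
If a density is $O(\eps^2)$-close to $\cG$, then stochastic gradient ascent on the log-likelihood over $\cG$ learns it to error $O(\eps)$.
\end{proposition}

\noindent Keeping the matrix away from singularity bounds the gradient at \emph{every} point of $\R^d$. The analysis therefore needs neither tail estimates nor uniform convergence.

\section{Polynomial densities and other technical preliminaries}

\subsection{Notation}

We identify distributions with their densities and write $\TV(f,g)=\frac12\int|f-g|$. Matrices carry the Frobenius inner product $\ip{\cdot,\cdot}$, and $P^\perp=\Id-P$ for an orthogonal projection $P$. The learner knows $k,\alpha,\beta,R$. We count time in the usual real-arithmetic model, with elementary functions and standard random draws at unit cost and eigendecompositions in polynomial time.

For nonsingular Gaussians $\cN=\cN(\mu,Q)$ and $\gamma=\cN(\hmu,\hQ)$, define $\Delta(\cN,\gamma)\ge0$ by
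\begin{equation}\label{eq:Delta}
\Delta(\cN,\gamma)^2=\|\hQ^{-1/2}(\mu-\hmu)\|^2+\|Q^{-1/2}(Q-\hQ)\hQ^{-1/2}\|_F^2 .
\end{equation}
The second term equals $\tr(\hQ^{-1}Q+Q^{-1}\hQ-2\,\Id)$. Hence $\Delta$ is unchanged when the same invertible affine map is applied to both Gaussians.

Let $\gamma_0=\cN(0,\Id)$, and let $(H_a)_{a\in\mathbb N^d}$ be the orthonormal basis of Hermite polynomials for $L^2(\gamma_0)$. The degree of $H_a$ is $|a|=\sum_ja_j$.

\begin{fact}[See \cite{Bog98,Jan97}]\label{fact:hermite}
\textup{(i)} If $h$ is smooth and $h,\|\nabla h\|\in L^2(\gamma_0)$, then
\[
\sum_a|a|\,\ip{h,H_a}^2=\E_{\gamma_0}\|\nabla h\|^2 .
\]
\textup{(ii) (Mehler's formula.)} For $0<\rho<1$ and $x\in\R^d$,
\[
\sum_a\rho^{|a|}H_a(x)^2=(1-\rho^2)^{-d/2}\exp\Bigl(\frac{\rho\|x\|^2}{1+\rho}\Bigr).
\]
\end{fact}

\subsection{Learning Gaussian mixtures via polynomial densities}\label{sec:model}

Fix a degree $\ell\ge1$ and a list $\cW=(\gamma_1,\dots,\gamma_L)$ of Gaussians $\gamma_j=\cN(\hmu_j,\hQ_j)$. Let $v_j(x)$ be the vector with entries $H_a(\hQ_j^{-1/2}(x-\hmu_j))$ for $|a|\le\ell$. Form the block-diagonal matrix
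\[
A(x)=\bigoplus_{j=1}^L\gamma_j(x)\,v_j(x)v_j(x)^\top,\qquad\text{of size }\ D=L\binom{d+\ell}{\ell}\le L(d+1)^\ell .
\]
Then $A(x)\succeq0$ and $\tr A(x)>0$ for all $x$, and $\int A=\Id$ by orthonormality. Consequently
\[
\cG(\cW,\ell)=\{g_M: M\succeq0,\ \tr M=1\},\qquad\text{where }\ g_M(x)=\ip{M,A(x)},
\]
is a convex family of probability densities. It contains every density $p^2\gamma_j$ with $\deg p\le\ell$: take $M=cc^\top$, where $c$ holds the coefficients of $p$ in block $j$ and zeros elsewhere.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\textsc{LearnMixture}}\label{alg:main}
\KwIn{Sample access to $\cM$, accuracy $\eps$}
Set $\eta=\eps^2/192$, $L=\lceil k/\eta^2\rceil$ and $\ell=\lceil(8k\kappa/\eta)^2\rceil$\;
$\cW\gets$ the outputs $\gamma_1,\dots,\gamma_L$ of $L$ independent runs of \textsc{CrudeGaussian} (Algorithm~\ref{alg:crude})\;
\Return $\hg=\textsc{FitDensity}(\cW,\ell,\eta)$ (Algorithm~\ref{alg:fit}), computed on fresh samples\;
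\end{algorithm}

We now derive the main theorem from the results of Sections~\ref{sec:crude} and~\ref{sec:poly}.

\begin{theorem}[Learning well-conditioned mixtures]\label{thm:main}
Let $\eps,\delta\in(0,1/2]$, and let $\cM$ be an $(\alpha,\beta,R)$-well-conditioned mixture of $k$ Gaussians with arbitrary weights. There is an algorithm that draws
\[
N=R^8\,d^{O(k^2\kappa^2/\eps^4)}\log(1/\delta)
\]
samples, runs in time $\poly(N)$, and outputs an explicit density and a sampler, each evaluated in time $\poly(N)$. With probability at least $1-\delta$, both the density and the law of the sampler's output are within total variation distance $\eps$ of $\cM$.
\end{theorem}

\noindent Since $R^8=d^{O(\log R)}$ and $\kappa,\log R=O(\tau)$, this implies Theorem~\ref{thm:informal}.

\begin{proof}
Run Algorithm~\ref{alg:main}, and let $\opt=\min_{g\in\cG(\cW,\ell)}\TV(\cM,g)$.

\smallskip\noindent\emph{Approximation.}
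By Lemma~\ref{lem:crude}, the references $\gamma_j$ come with hidden labels $I_j$, drawn independently from $\lambda$, such that $\E\,\Delta(\cN_{I_j},\gamma_j)\le15k\kappa$. Lemma~\ref{lem:approx} then gives densities $p_j^2\gamma_j\in\cG(\cW,\ell)$ with
\[
\E\,\TV(\cN_{I_j},p_j^2\gamma_j)\le\frac{15k\kappa}{2\sqrt\ell}\le\eta .
\]
Let $\widehat\lambda_i$ be the fraction of labels equal to $i$. Then
\[
\E\,\TV\Bigl(\cM,\frac1L\sum_j\cN_{I_j}\Bigr)\le\sum_i\E|\widehat\lambda_i-\lambda_i|\le\sum_i\sqrt{\lambda_i/L}\le\sqrt{k/L}\le\eta .
\]
The density $\frac1L\sum_jp_j^2\gamma_j$ belongs to $\cG(\cW,\ell)$, so the triangle inequality gives
\begin{equation}\label{eq:opt}
\E\,\opt\le2\eta .
\end{equation}

\noindent\emph{Learning.}
Apply Proposition~\ref{prop:fit} conditionally on $\cW$, and then Jensen's inequality. This gives $\E\,\TV(\cM,\hg)\le2\sqrt{3\eta}=\eps/4$. Repeat Algorithm~\ref{alg:main} independently $J=\lceil8\eps^{-2}\log(1/\delta)\rceil$ times and output the average of the $J$ densities. Its error is at most the average of the $J$ errors, which lie in $[0,1]$. By Hoeffding's inequality, that average exceeds $\eps/2$ with probability at most $e^{-J\eps^2/8}\le\delta$. To sample, choose one of the $J$ densities uniformly and apply Lemma~\ref{lem:sample} with error $\eps/2$.

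\smallskip\noindent\emph{Cost.}
Each repetition uses $O(L(R^2+d)^4+D^2/\eta^4)$ samples, where $D\le L(d+1)^\ell$ and $\ell=O(k^2\kappa^2/\eps^4)$. All computations take time polynomial in these quantities.
\end{proof}

\section{Obtaining a crude estimate of a random component}\label{sec:crude}

For a data set $Y_1,\dots,Y_n$ in a Euclidean space, the \emph{PCA projection} is the orthogonal projection onto the span of the top $k$ eigenvectors of $\frac1n\sum_tY_tY_t^\top$. It is the identity if the space has dimension at most $k$. We apply this both in $\R^d$ and in the space of symmetric $d\times d$ matrices.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\textsc{CrudeGaussian}}\label{alg:crude}
\KwIn{Sample access to $\cM$}
Set $n=\lceil C(R^2+d)^4\rceil$ for a large absolute constant $C$\;
$P\gets$ the PCA projection of $n$ samples; define $Y(x)=(P^\perp x)(P^\perp x)^\top$\;
$\Pi\gets$ the PCA projection of the matrices $Y(x)$, for $n$ new samples $x$\;
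Draw one more sample $x$ and set $\hmu=Px$\;
$\hQ\gets$ the matrix $\Pi Y(x)$ with all eigenvalues below $\alpha$ raised to $\alpha$\;
\Return $\gamma=\cN(\hmu,\hQ)$\;
\end{algorithm}

\begin{lemma}\label{lem:crude}
Let $I\sim\lambda$ be the index of the component that generated the last sample in Algorithm~\ref{alg:crude}. Then $\E\,\Delta(\cN_I,\gamma)\le15k\kappa$.
\end{lemma}

\noindent Both halves of the proof use the following form of the standard guarantee for spectral projection.

\begin{lemma}\label{lem:pca}
Let $(I,Y)$ be a random pair with $I\in[k]$, and write $m_I=\E[Y\mid I]$. Suppose that $\E[\operatorname{Cov}(Y\mid I)]\preceq\sigma^2\Id$. Let $\Pi$ be the PCA projection of $n\ge\E\|Y\|^4/\sigma^4$ independent copies of $Y$, all independent of $(I,Y)$. Then
\[
\E\|\Pi^\perp m_I\|^2\le3k\sigma^2\qquad\text{and}\qquad\E\|\Pi Y-m_I\|^2\le4k\sigma^2 .
\]
\end{lemma}

\begin{proof}
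Write $S=\E\,YY^\top=S_0+S_1$. Here $S_0=\E\,m_Im_I^\top$ has rank at most $k$, and $S_1=\E[\operatorname{Cov}(Y\mid I)]$ satisfies $0\preceq S_1\preceq\sigma^2\Id$. Let $\widehat S$ be the empirical version of $S$, and let $\xi=\|\widehat S-S\|_F$. Then $\E\xi\le(\E\|Y\|^4/n)^{1/2}\le\sigma^2$.

By Weyl's inequality, all eigenvalues of $\widehat S$ after the $k$th are at most $\sigma^2+\xi$. Since $S_0\preceq\widehat S+\xi\,\Id$, we get $\Pi^\perp S_0\Pi^\perp\preceq(\sigma^2+2\xi)\Id$. This matrix has rank at most $k$, so
\[
\E\|\Pi^\perp m_I\|^2=\E\tr(\Pi^\perp S_0\Pi^\perp)\le k(\sigma^2+2\E\xi)\le3k\sigma^2 .
\]
Finally, $\Pi Y-m_I$ is the orthogonal sum of $-\Pi^\perp m_I$ and $\Pi(Y-m_I)$, and $\E\|\Pi(Y-m_I)\|^2=\E\tr(\Pi S_1)\le k\sigma^2$.
\end{proof}

\subsection{Estimating the mean}

Choose $C$ so that $\E_{\cM}\|x\|^8\le n\beta^4$. This is possible because $\E_{\cM}\|x\|^8=O((R^2+\beta d)^4)$ and $\beta\ge1$. In particular $\E_{\cM}\|x\|^4\le n\beta^2$, so Lemma~\ref{lem:pca} applies with $Y=x$ and $\sigma^2=\beta$. Writing $b_i=P^\perp\mu_i$, we obtain
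\begin{equation}\label{eq:mean}
\E\|b_I\|^2\le3k\beta\qquad\text{and}\qquad\E\|\hmu-\mu_I\|^2\le4k\beta .
\end{equation}

\subsection{Estimating the covariance}

Condition on $P$. Given $I=i$, the vector $P^\perp x$ is Gaussian with mean $b_i$ and covariance $C_i=P^\perp Q_iP^\perp\preceq\beta\,\Id$. So $Y=Y(x)$ has conditional mean $m_i=C_i+b_ib_i^\top$. For symmetric $B$ with $\|B\|_F=1$, the formula for the variance of a Gaussian quadratic form gives
\[
\operatorname{Var}\bigl(\ip{B,Y}\mid I=i\bigr)=2\|C_i^{1/2}BC_i^{1/2}\|_F^2+4\|C_i^{1/2}Bb_i\|^2\le2\beta^2+4\beta\|b_i\|^2 .
\]
Also $\E\|Y\|_F^4\le\E\|x\|^8\le n\beta^4$. Hence Lemma~\ref{lem:pca} applies with $\sigma^2=2\beta^2+4\beta\sum_i\lambda_i\|b_i\|^2$. By \eqref{eq:mean}, the average of $\sigma^2$ over $P$ is at most $14k\beta^2$, and therefore $\E\|\Pi Y-m_I\|_F^2\le56k^2\beta^2$.

Since $P$ has rank at most $k$, the matrix $Q_i-C_i=PQ_i+P^\perp Q_iP$ has Frobenius norm at most $2\sqrt k\,\beta$. Moreover, $\hQ$ is the Frobenius projection of $\Pi Y$ onto the convex set $\{Q\succeq\alpha\,\Id\}$, which contains $Q_I$. Thus
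\begin{equation}\label{eq:cov}
\E\|\hQ-Q_I\|_F\le\E\|\Pi Y-m_I\|_F+\E\|b_I\|^2+2\sqrt k\,\beta\le13k\beta .
\end{equation}

\subsection{Putting the estimates together}

\begin{proof}[Proof of Lemma~\ref{lem:crude}]
As $Q_I,\hQ\succeq\alpha\,\Id$, definition \eqref{eq:Delta} gives $\Delta(\cN_I,\gamma)\le\|\hmu-\mu_I\|/\sqrt\alpha+\|\hQ-Q_I\|_F/\alpha$. By \eqref{eq:mean} and \eqref{eq:cov}, the expectation of this is at most $2\sqrt{k\kappa}+13k\kappa\le15k\kappa$.
\end{proof}

\section{Existence and learning of a polynomial density}\label{sec:poly}

\subsection{Existence of a polynomial density}

\begin{lemma}\label{lem:approx}
For any nonsingular Gaussians $\cN,\gamma$ and any $\ell\ge1$, there is a polynomial $p$ of degree at most $\ell$ such that $\int p^2\gamma=1$ and
\[
\TV(\cN,p^2\gamma)\le\frac{\Delta(\cN,\gamma)}{2\sqrt\ell}.
\]
\end{lemma}

\begin{proof}
The statement is affine invariant, so assume $\gamma=\gamma_0$ and $\cN=\cN(\mu,Q)$. Norms of functions are taken in $L^2(\gamma_0)$. The function $h=\sqrt{\cN/\gamma_0}$ has norm one, and $\nabla h=\frac h2\bigl(x-Q^{-1}(x-\mu)\bigr)$. Substituting $x=\mu+Q^{1/2}z$ with $z\sim\gamma_0$, we find
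\[
4\,\E_{\gamma_0}\|\nabla h\|^2=\E_{x\sim\cN}\|x-Q^{-1}(x-\mu)\|^2=\|\mu\|^2+\|Q^{1/2}-Q^{-1/2}\|_F^2=\Delta(\cN,\gamma_0)^2 .
\]
Split the Hermite expansion of $h$ by degree as $h=h_{\le\ell}+h_{>\ell}$. By Fact~\ref{fact:hermite}(i), $\|h_{>\ell}\|^2\le\Delta(\cN,\gamma_0)^2/(4\ell)$.

Let $c=\|h_{\le\ell}\|$, which is positive because $h$ has positive mean, and let $p=h_{\le\ell}/c$. Then $\|p\|=1$ and $\ip{h,p}=c$. By Cauchy--Schwarz,
\begin{equation}\label{eq:tail}
\TV(\cN,p^2\gamma_0)=\tfrac12\,\E_{\gamma_0}|h^2-p^2|\le\tfrac12\|h-p\|\,\|h+p\|=\sqrt{1-c^2}=\|h_{>\ell}\| .
\end{equation}
Combining the two bounds proves the lemma.
\end{proof}

\subsection{Learning polynomial densities using the log-likelihood}

We use the notation of Section~\ref{sec:model}. For $\eta\in(0,1)$, let
\[
\cK=\{M: M\succeq(\eta/D)\,\Id,\ \tr M=1\}.
\]
To project a symmetric matrix onto $\cK$ in Frobenius norm, one diagonalizes it and projects its vector of eigenvalues onto the corresponding simplex. The matrix $G_t$ below is the gradient of $M\mapsto\log g_M(x_t)$ at $M_t$.

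\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\textsc{FitDensity}$(\cW,\ell,\eta)$}\label{alg:fit}
\KwIn{Sample access to a density $q$}
Set $T=\lceil D^2/\eta^4\rceil$, $s=\eta^3/D^2$ and $M_1=\Id/D$\;
\For{$t=1,\dots,T$}{
Draw $x_t\sim q$ and set $G_t=A(x_t)/g_{M_t}(x_t)$\;
$M_{t+1}\gets$ the projection of $M_t+sG_t$ onto $\cK$\;
}
\Return $\hg=\frac1T\sum_{t=1}^Tg_{M_t}$\;
\end{algorithm}

\begin{proposition}\label{prop:fit}
Let $q$ be any density on $\R^d$, and let $\opt=\min_{g\in\cG(\cW,\ell)}\TV(q,g)$. Algorithm~\ref{alg:fit} runs in time $\poly(D/\eta)$ and returns $\hg\in\cG(\cW,\ell)$ with
\[
\E\,\TV(q,\hg)\le2\sqrt{\opt+\eta}.
\]
\end{proposition}

\begin{proof}
Let $M^*$ attain $\opt$, and put $M=(1-\eta)M^*+\eta\,\Id/D\in\cK$. Then $\theta=\TV(q,g_M)$ is at most $\opt+\eta$.

Since $M_t\in\cK$, we have $g_{M_t}\ge(\eta/D)\tr A$ everywhere. Hence $\|G_t\|_F\le\tr G_t\le D/\eta$. Also $\ip{G_t,M_t}=1$. Projection onto $\cK$ does not increase the distance to $M$, so
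\[
\|M_{t+1}-M\|_F^2\le\|M_t-M\|_F^2-2s\Bigl(\frac{g_M(x_t)}{g_{M_t}(x_t)}-1\Bigr)+\frac{s^2D^2}{\eta^2}.
\]
Summing over $t$ and using $\|M_1-M\|_F\le1$ gives
\[
\frac1T\sum_{t=1}^T\frac{g_M(x_t)}{g_{M_t}(x_t)}\le1+\frac1{2sT}+\frac{sD^2}{2\eta^2}\le1+\eta .
\]
Now take expectations. The sample $x_t$ is independent of $M_t$, and $y\mapsto1/y$ is convex, so
\begin{equation}\label{eq:foc}
\E\int\frac{q\,g_M}{\hg}\le\frac1T\sum_{t=1}^T\E\int\frac{q\,g_M}{g_{M_t}}\le1+\eta .
\end{equation}

To turn this into a distance bound, let $w=\min(q,g_M)$. Then $\int w=1-\theta$ and $w^2\le q\,g_M$. By Cauchy--Schwarz and $\int\hg=1$,
\[
\Bigl(\int|w-\hg|\Bigr)^2\le\int\frac{(w-\hg)^2}{\hg}=\int\frac{w^2}{\hg}-2(1-\theta)+1\le\int\frac{q\,g_M}{\hg}-1+2\theta .
\]
By \eqref{eq:foc}, $\E\int|w-\hg|\le\sqrt{\eta+2\theta}$. Since $\int|q-w|=\theta\le1$, we conclude that
\[
\E\,\TV(q,\hg)\le\tfrac12\bigl(\theta+\sqrt{\eta+2\theta}\bigr)\le2\sqrt{\opt+\eta}.\qedhere
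\]
\end{proof}

\subsection{Sampling from a polynomial density}

\begin{lemma}\label{lem:sample}
Let $K=eL(d+1)^\ell$ and $\eps\in(0,1/2]$. Given $g_M\in\cG(\cW,\ell)$, one can sample from a distribution within total variation distance $\eps$ of $g_M$ in time $\poly(K)\log(1/\eps)$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:hermite}(ii) with $\rho=1/(d+1)$. As an inequality between functions on $\R^d$,
\[
\gamma_0\sum_{|a|\le\ell}H_a^2\le\rho^{-\ell}\gamma_0\sum_a\rho^{|a|}H_a^2=\rho^{-\ell}(1-\rho)^{-d}\,\cN\bigl(0,\tfrac{1+\rho}{1-\rho}\Id\bigr)\le e(d+1)^\ell\,\cN\bigl(0,(1+\tfrac2d)\Id\bigr).
\]
Change variables in each block of $A$, and use $M\preceq\Id$. This gives $g_M\le\tr A\le K\nu$, where $\nu=\frac1L\sum_j\cN(\hmu_j,(1+\frac2d)\hQ_j)$.

So we draw $x\sim\nu$ and accept it with probability $g_M(x)/(K\nu(x))$. Each round accepts with probability $1/K$, and an accepted point has law exactly $g_M$. If $\lceil K\log(1/\eps)\rceil$ rounds all reject, which happens with probability at most $\eps$, we output $0$.
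\end{proof}

\noindent This completes the proof of Theorem~\ref{thm:main}.

\section{Further consequences}\label{sec:ext}

The learning step in the proof of Theorem~\ref{thm:main} used only \eqref{eq:opt}. Any other choice of $\cW$ and $\ell$ with $\E\,\opt\le2\eta$, where $\eta=\eps^2/192$, therefore yields the same conclusion. The cost is that of producing $\cW$ plus $\poly(L(d+1)^\ell/\eps)$, all multiplied by $O(\eps^{-2}\log(1/\delta))$. We give two such choices.

\subsection{Improving the dependence on the accuracy}

\begin{theorem}\label{thm:log}
If a lower bound $\lmin$ on the weights is known, then Theorem~\ref{thm:main} holds with
\[
N=R^8\,d^{O((k\kappa/\lmin)^2\log(1/\eps))}\log(1/\delta).
\]
\end{theorem}

\noindent The reason is that the Hermite tail in \eqref{eq:tail} decays geometrically.

\begin{lemma}\label{lem:geom}
The bound in Lemma~\ref{lem:approx} can be replaced by $2\exp\bigl(-\ell/(2\Delta^2+10)\bigr)$, where $\Delta=\Delta(\cN,\gamma)$.
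\end{lemma}

\begin{proof}
Keep the notation of that proof, and rotate so that $Q=\operatorname{diag}(s_j)$. Put $\theta_j=(s_j-1)/(s_j+1)$ and $u_j=\mu_j/(s_j+1)$. Then $h\gamma_0=\sqrt{\cN\gamma_0}=c_0\,\cN(u,\operatorname{diag}(1+\theta_j))$ for a constant $c_0>0$, and
\begin{equation}\label{eq:theta}
\sum_j\Bigl(\frac{\theta_j^2}{1-\theta_j^2}+\frac{u_j^2}{(1-\theta_j)^2}\Bigr)=\frac{\Delta^2}4 .
\end{equation}
For $0<r<1$, the Ornstein--Uhlenbeck operator that multiplies each $H_a$ by $r^{|a|/2}$ sends $h$ to $c_0\,\cN(\sqrt r\,u,\operatorname{diag}(1+r\theta_j))/\gamma_0$. The squared norm of this function is a Gaussian integral:
\[
F(r):=\sum_ar^{|a|}\ip{h,H_a}^2=c_0^2\prod_j(1-r^2\theta_j^2)^{-1/2}\exp\Bigl(\frac{ru_j^2}{1-r\theta_j}\Bigr).
\]
The right side is analytic in the disc $|r|<1/\max_j|\theta_j|$, so the series converges to it throughout that disc.

By \eqref{eq:theta}, $1-|\theta_j|\ge(1-\theta_j^2)/2\ge2/(\Delta^2+4)$. Let $r_0=1+1/(\Delta^2+4)\le5/4$. For $1\le r\le r_0$ it follows that $1\pm r\theta_j\ge(1\pm\theta_j)/2$, and hence
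\[
(\log F)'(r)=\sum_j\Bigl(\frac{r\theta_j^2}{1-r^2\theta_j^2}+\frac{u_j^2}{(1-r\theta_j)^2}\Bigr)\le\frac{5\Delta^2}4 .
\]
As $F(1)=1$, we get $F(r_0)\le e^{5/4}<4$. Therefore $\|h_{>\ell}\|^2\le4r_0^{-\ell}\le4e^{-\ell/(\Delta^2+5)}$, and \eqref{eq:tail} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Let $\Delta_0=30k\kappa/\lmin$. By Lemma~\ref{lem:crude} and Markov's inequality, $\Pr[\Delta(\cN_I,\gamma)>\Delta_0]\le\lmin/2$. So for each $i$, one run of Algorithm~\ref{alg:crude} has $I=i$ and $\Delta(\cN_i,\gamma)\le\Delta_0$ with probability at least $\lmin/2$. After $L=\lceil(2/\lmin)\log(k/\eta)\rceil$ runs, every component has such a reference, except with probability $\eta$. In that case Lemma~\ref{lem:geom} with $\ell=O(\Delta_0^2\log(1/\eta))$ gives $\opt\le\eta$. Hence $\E\,\opt\le2\eta$.
\end{proof}

\subsection{Removing the conditioning assumption}

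Conditioning was used only in Section~\ref{sec:crude}. We can replace that section by the following much deeper result, which rests on the sum-of-squares method.

\begin{fact}[{Ivkov and Kothari \cite[Theorem 1.4]{IK22}}]\label{fact:IK}
For every $\zeta\in(0,1/2)$ there are $n=d^{\poly(1/\zeta)}$, $B=\poly(1/\zeta)$ and an algorithm with the following guarantee. Its input is $n$ independent samples from $\cN(\mu,Q)$, with $Q\succ0$, of which an adversary has replaced up to $(1-\zeta)n$. It runs in time $n^{\poly(1/\zeta)}$, times a polynomial in the bit complexity of the input and of $Q$. It outputs $2^{\poly(1/\zeta)}$ pairs, and with probability at least $0.99$ one pair $(\hmu,\hQ)$ satisfies
\[
(\mu-\hmu)(\mu-\hmu)^\top\preceq B(Q+\hQ),\qquad\hQ/B\preceq Q\preceq B\hQ,\qquad\|\hQ^{-1/2}Q\hQ^{-1/2}-\Id\|_F\le B .
\]
\end{fact}

\begin{theorem}\label{thm:general}
For every mixture of $k$ Gaussians with nonsingular covariances, the conclusion of Theorem~\ref{thm:main} holds with $N=d^{\poly(k/\eps)}\log(1/\delta)$, up to the bit-complexity factor of Fact~\ref{fact:IK} in the running time.
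\end{theorem}

\begin{proof}
Let $\zeta=\eta/(4k)$, and call $\cN_i$ \emph{heavy} if $\lambda_i\ge2\zeta$. The other components have total weight at most $\eta/2$. Fix a heavy $\cN_i$ and draw $n$ samples from $\cM$. By a Chernoff bound, with probability at least $0.99$ at least $\zeta n$ of them come from $\cN_i$. Redrawing the others from $\cN_i$ would give $n$ independent samples from $\cN_i$, so our sample is then a valid input for Fact~\ref{fact:IK}. The three inequalities there imply $\Delta(\cN_i,\cN(\hmu,\hQ))^2\le B(B+1)+B^3$, as one sees by changing coordinates so that $\hQ=\Id$.

Run the algorithm on $O(\log(k/\eta))$ independent batches. Let $\cW$ consist of $\gamma_0$ and all outputs with $\hQ\succ0$, so that $L=2^{\poly(k/\eps)}$. Except with probability $\eta/2$, every heavy component has a reference with $\Delta\le\poly(k/\eps)$. In that case Lemma~\ref{lem:approx} with $\ell=\poly(k/\eps)$ approximates each heavy component within $\eta$, so $\opt\le3\eta/2$. Hence $\E\,\opt\le2\eta$.
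\end{proof}

\end{document}
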